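\documentclass[11pt,oneside,a4paper]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\title{Hecke algebras and categorical Hall algebras of surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\MM}{\mathfrak{M}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
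\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\bk}{\mathbf{k}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ul}{ul}

\begin{document}

\begin{abstract}
P\u adurariu decomposed the derived category of the stack of zero-dimensional sheaves on a smooth surface $S$ into products of categories $\M(d)_w$ defined by weight conditions. We determine these categories for every quasi-projective $S$ and every $(d,w)$: the category $\M(d)_w$ consists of the perfect modules over a degenerate affine Hecke algebra on $S^n$, where $n=\gcd(d,w)$. For projective $S$, it depends only on $n$ and on $D^b(S)$.
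\end{abstract}

\maketitle

\section{Introduction}

\subsection{Hall algebras of surfaces}
Let $S$ be a smooth connected quasi-projective surface over $\C$. Let $\MM_d$ be the derived stack of sheaves of length $d$ on $S$, and let $M_d:=\Sym^d(S)$. The Hall product $\star$ of Porta--Sala \cite{PS} makes $\bigoplus_d D^b(\MM_d)$ monoidal. The main theorem of \cite{P} is a semi-orthogonal decomposition
\begin{equation}\label{sod}
D^b(\MM_d)_w=\Big\langle \M(d_1)_{w_1}\otimes\cdots\otimes\M(d_k)_{w_k}\Big\rangle,
\end{equation}
indexed by the partitions of $(d,w)$ with $w_1/d_1>\cdots>w_k/d_k$. The factors, now called quasi-BPS categories, are defined by local weight conditions. We compute them in terms of $S$.

\subsection{The summands of the Hall algebra}
Put $\HH_n(S):=\M(n)_0$. We have $\MM_1\cong\cS\times B\C^*$, where $\cS:=\operatorname{Spec}_S(\OO_S\oplus\omega_S[1])$. Thus $\HH_1(S)=D^b(\cS)$.

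\begin{thm}\label{thmA}
For all $(d,w)$, there is an equivalence $\M(d)_w\simeq\HH_{\gcd(d,w)}(S)$. Hence
\[D^b(\MM_d)_w=\Big\langle \HH_{n_1}(S)\otimes\cdots\otimes\HH_{n_k}(S)\Big\rangle,\]
with one summand for each expression $(d,w)=\sum n_iv_i$ by primitive vectors $v_i$ of strictly decreasing slopes. In particular, $\M(d)_w\simeq D^b(\cS)$ if $\gcd(d,w)=1$.
\end{thm}

The equivalence is constructed globally. Let $u,v$ be a basis of $\mathbb{Z}^2$. We multiply an object of class $nv$ by a symmetric or exterior power of an object of class $u$, and project to the quasi-BPS category of class $n(u+v)$. A categorical five-term relation shows that this functor is an equivalence.

\subsection{Hecke algebras and derived invariance}
We identify endofunctors of $\QCoh(S^n)$ with kernels on $S^n\times S^n$, so that monads are algebras under convolution. A permutation $g\in\fS_n$ gives a kernel, the structure sheaf of its graph, again denoted by $g$. Write $s_i=(i,i+1)$.

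Let $L:=\omega_S^{-1}[-2]$, and let $L_i$ be the functor of tensoring with $L$ on the $i$th factor. The graphs of $1$ and $(ij)$ meet cleanly along the locus $\Delta_{ij}$ where $x_i=x_j$, with normal bundle $T_S$ in each graph. Therefore $\Hom(L_i,(ij))=\Gamma(\Delta_{ij},\OO)$. Let $\tau_{ij}\colon L_i\to(ij)$ correspond to $1$.

\begin{thm}\label{thmB}
The category $\HH_n(S)$ is the category of perfect modules over an algebra $\cH_n$ containing $\OO_{S^n}\rtimes\fS_n$. There are pairwise commuting morphisms $z_i\colon L_i\to\cH_n$ such that
\begin{equation}\label{hecke}
z_i-s_iz_{i+1}s_i=\tau_{i,i+1},\qquad s_iz_js_i=z_j\quad(j\neq i,i+1),
\end{equation}
and the monomials $gz^\alpha$ give an isomorphism
\begin{equation}\label{pbw}
\bigoplus_{g\in\fS_n,\ \alpha\in\mathbb{N}^n}g\,L_1^{\alpha_1}\cdots L_n^{\alpha_n}\xrightarrow{\ \sim\ }\cH_n.
\end{equation}
\end{thm}

\begin{thm}\label{thmC}
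Let $S$ and $S'$ be smooth projective surfaces with $D^b(S)\simeq D^b(S')$. If $\gcd(d,w)=\gcd(d',w')$, then $\M_S(d)_w\simeq\M_{S'}(d')_{w'}$.
\end{thm}

The equivalence $D^b(S)\simeq D^b(S')$ need not preserve zero-dimensional sheaves, so Theorem \ref{thmC} is not a local statement. It is also not a formal consequence of Theorem \ref{thmB}, because \eqref{hecke} does not record higher homotopies. We prove it by reconstructing $\cH_n$ from the induction functors between large symmetric powers of $D^b(S)$. This uses projectivity, and we do not know whether that hypothesis can be removed.

Replacing $\tau$ by zero in \eqref{hecke} gives the algebra which describes $D^b([\cS^n/\fS_n])$. For projective $S$ and $n\geq3$, the term $\tau$ cannot be eliminated, see Proposition \ref{notsym}.

\subsection{Previous work}
Bu--P\u adurariu--Toda \cite{BPT} extended \eqref{sod} to a large class of stacks, including stacks of semistable sheaves on surfaces. Their summands are again given by weight conditions. In \cite{T}, the categories of weight zero appear as Hecke operators.

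The closest work on the structure of $\M(d)_w$ is due to P\u adurariu--Toda. For $\A^2$, they computed its localized equivariant K-theory \cite{PT1}, using objects which go back to Negu\c t and Gorsky--Negu\c t \cite{GN}. They also proved a support lemma in the coprime case \cite{PT2}. In \cite{PT3}, they computed the rank of the localized K-theory for toric surfaces. Both \cite{PT1} and \cite{PT3} predict a relation with symmetric product orbifolds, which our theorems make precise. Hall categories of the commuting stack are studied by other methods in \cite{C}, \cite{BLM}. Our results concern arbitrary surfaces; the statements on $\A^2$ are auxiliary, and we include their proofs.

Several ideas are borrowed from elsewhere. Section \ref{plane} imitates the fact that a cusp form on $GL(d)$ is detected by its Whittaker coefficient. Proposition \ref{five} is modelled on the five-term relation of Garsia--Mellit \cite{GM}. Relations of the form \eqref{hecke} over a Frobenius algebra occur in \cite{CG}, \cite{Sa}, and the Serre functor enters the Heisenberg categories of \cite{GKL} in a similar way. Section \ref{invariance} is a derived version of the centralizer construction of Molev--Olshanski \cite{MO}.

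\subsection{Structure of the paper}
Section \ref{prelim} contains weight estimates for Hall products, and Section \ref{plane} treats the plane. Theorems \ref{thmA}, \ref{thmB} and \ref{thmC} are proved in Sections \ref{surfaces}, \ref{heckesec} and \ref{invariance}, respectively.

\subsection{Notations and conventions}
Categories are dg and functors are derived. Adjoints are taken in Ind-completions. Generation allows direct summands, and a perfect module is a compact module.

For $v=(d,w)=(d_v,w_v)$ with $d\geq1$, write $\mu(v)=w/d$, $\D_v=D^b(\MM_d)_w$ and $\M_v=\M(d)_w$. The tautological bundle has weight one. In $A\star B$, the factor $A$ corresponds to the subsheaf. We denote by $R_{v_1,v_2}$ the right adjoint of $\star\colon\D_{v_1}\otimes\D_{v_2}\to\D_{v_1+v_2}$.

\section{Hall products and weights}\label{prelim}

\subsection{Preliminaries}

\subsubsection{}
We use \eqref{sod} in the following form.

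\begin{thm}[{\cite[Theorem 1.1]{P}, see also \cite{BPT}}]\label{P}
If $\mu(v_1)>\cdots>\mu(v_k)$, the Hall product is fully faithful on $\M_{v_1}\otimes\cdots\otimes\M_{v_k}$. The images with $\sum v_i=v$ form a semi-orthogonal decomposition of $\D_v$ over $M_d$.
\end{thm}

In particular, the projections to the summands commute with \'etale base change on $M_d$.

\subsubsection{}
A finite subset of $S$ has a neighborhood with an \'etale map to $\A^2$ which is injective on the subset. So, \'etale locally on $M_d$, the stack $\MM_d$ and its stacks of filtrations agree with those of $\A^2$. The word \emph{locally} refers to these identifications.

Over the locus of disjoint cycles in $M_a\times M_b$, the stack $\MM_{a+b}$ becomes $\MM_a\times\MM_b$, and filtrations split according to support. A Hall product thus becomes the direct sum, over the ways of distributing the supports of its factors between the two cycles, of exterior products of Hall products. We call this \emph{factorization}.

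\subsubsection{}
Let $S=\A^2$, $G=GL(d)$ and $\fg=\mathfrak{gl}(d)$. Let $B\subset G$ be the upper triangular subgroup and $\fn$ the nilradical of its Lie algebra. The roots of $\fn$ are positive, with simple roots $\alpha_1,\dots,\alpha_{d-1}$ and half sum $\rho$.

The Koszul equivalence, see \cite[Section 3]{P}, identifies $D^b(\MM_d)$ with the category of graded matrix factorizations of $W=\Tr z[x,y]$ on $\fg^3/G$, where $z$ has degree $2$. Put $\mu=\mu(v)$ and $\mathbf 1=(1,\dots,1)$. Then $\M_v$ consists of the factorizations whose terms are sums of bundles $\OO\otimes\Gamma(\chi)$ with highest weight $\chi$ satisfying
\begin{equation}\label{window}
\chi+\rho\in\mu\mathbf 1+\sum_{\alpha>0}\left[-\tfrac32,\tfrac32\right]\alpha .
\end{equation}
We call these finitely many representations \emph{admissible}. Equivalently, all their weights lie in $\mu\mathbf 1+\operatorname{Conv}(\fS_d\cdot2\rho)$. Objects of $\Ind\M_v$ are represented by factorizations of the same kind, with infinite sums allowed.

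\subsection{Weight estimates}

\subsubsection{}\label{top}
Let $d=a+b$ with $a,b\geq1$, and let $\lambda$ be the cocharacter scaling the first $a$ coordinates. \emph{Weight} will mean $\lambda$-weight. Let $\fl$ and $\fu$ be the parts of $\fg$ of weights $0$ and $1$, and consider
\[\fl^3/G^\lambda\xleftarrow{\ q\ }(\fl\oplus\fu)^3/G^{\lambda\geq0}\xrightarrow{\ p\ }\fg^3/G.\]
Under the Koszul equivalence, the Hall product and its right adjoint are
\[p_*\big(q^*(-)\otimes\det\fu^{-1}\big)[ab]\qquad\text{and}\qquad q_*p^*(-)\otimes\det\fu^{-1}[-ab].\]
For the first formula see \cite[Proposition 3.1]{P}. The second follows because $\omega_p=\det\fu^{-2}$.

Write $F^\lambda$ for the restriction of $F$ to $\fl^3/G^\lambda$. Each weight component of $q_*p^*F$ has a finite filtration whose associated graded is the corresponding component of $F^\lambda\otimes\Sym(\fu^*)^{\otimes3}\otimes\bigwedge\fu^*$. Suppose that $F^\lambda$ has weights at most $t+ab$, and let $v_1=(a,w_1)$. Then $R_{v_1,v_2}F=0$ for $w_1>t$. For $w_1=t$, it is the weight $t+ab$ part of $F^\lambda$ tensored with $\det\fu^{-1}[-ab]$.

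\subsubsection{}\label{criterion}
Admissible representations have weights in $[a\mu-ab,a\mu+ab]$. Their parts of weight $a\mu+ab$, tensored with $\det\fu^{-1}$, are admissible for $G^\lambda$. Together with Theorem \ref{P}, this gives the following for every $S$.
\begin{itemize}
\item An object $F\in\Ind\D_v$ lies in $\Ind\M_v$ if and only if $R_{v_1,v_2}F=0$ whenever $\mu(v_1)>\mu(v_2)$.
\item The inclusion $\M_v\subset\D_v$ has a left adjoint $\pr$. It kills $\D_{v_1}\star\D_{v_2}$ if $\mu(v_1)>\mu(v_2)$.
\item If $\mu(v_1)=\mu(v_2)$, then $R_{v_1,v_2}$ sends $\M_v$ to $\M_{v_1}\otimes\M_{v_2}$.
\end{itemize}

\begin{lemma}\label{mackey}
Let $S=\A^2$ and $F=A_1\star\cdots\star A_k$, where $A_i\in\M_{v_i}$ and $v_i=(d_i,w_i)$. Then $F^\lambda\otimes\det\fu^{-1}[-ab]$ has a finite filtration, functorial in the $A_i$, indexed by the tuples $(a_i)$ with $0\leq a_i\leq d_i$ and $\sum a_i=a$. The piece indexed by $(a_i)$ has weights at most $\sum\lfloor a_i\mu(v_i)\rfloor$. If $a_i\in\{0,d_i\}$ for all $i$, its part of that weight is
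\[\Big(\mathop{\star}_{a_i=d_i}A_i\Big)\boxtimes\Big(\mathop{\star}_{a_i=0}A_i\Big).\]
\end{lemma}

\begin{proof}
Let $Q$ be the parabolic subgroup defining the product, with Lie algebra $\mathfrak q$ and nilradical $\fv$. Then $F=R\Gamma(G/Q,K)$, where $K$ is the pushforward of $(\boxtimes A_i)\otimes\det\fv^{-1}[\dim\fv]$ from $G\times^Q\mathfrak q^3$ to $G/Q\times\fg^3$.

Filter $F^\lambda$ by local cohomology along the attracting strata of $G/Q$. The fixed components $Z$ are indexed by the tuples $(a_i)$. Over $Z$, write $\fv=\fv^+\oplus\fv^0\oplus\fv^-$ according to weights. The normal bundle of the stratum is $(\fv^+)^*$, and its functions along the attracting directions are $\Sym\fv^-$. The restriction of $K$ to $Z\times\fl^3$ is supported on $(\mathfrak q\cap\fl)^3$, with excess Koszul factor $\bigwedge(\fv^+\oplus\fv^-)^{\otimes3}$. So in each weight the piece is finitely filtered by the pushforward of
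\[(\boxtimes A_i^\lambda)\otimes\det\fv^{-1}\otimes\textstyle\bigwedge(\fv^+\oplus\fv^-)^{\otimes3}\otimes\Sym\big(\fv^-\oplus(\fv^+)^*\big)\otimes\det(\fv^+)^{-1}.\]
The top weight part of the factors following $\boxtimes A_i^\lambda$ is
\[\det(\fv^0)^{-1}\otimes\det\fv^+\otimes\det(\fv^-)^{-1}.\]
It has weight $\sum_{i\neq j}a_ib_j$, where $b_j=d_j-a_j$. The object $A_i^\lambda$ has weights at most $\lfloor a_i\mu(v_i)\rfloor+a_ib_i$. Adding these gives the bound.

If all $a_i\in\{0,d_i\}$, then $Z=G^\lambda/(Q\cap G^\lambda)$ and $\det\fu=\det\fv^+\otimes\det(\fv^-)^{-1}$. We obtain the stated product. No shift occurs. Indeed, for $r=\operatorname{rk}\fv^+$, the Koszul factors of $x,y,z$ and the local cohomology contribute $[r],[r],[-r],[-r]$, and $\dim\fv-ab=\operatorname{rk}\fv^0$.
\end{proof}

In particular, $\M_{v_1}\star\M_{v_2}\subset\M_{v_1+v_2}$ if $\mu(v_1)=\mu(v_2)$.

\section{The Hall algebra of the plane}\label{plane}

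In this section $S=\A^2$. Separating traces gives $\M_v=\Perf\C[x,y,z]\otimes\M^0_v$, where $\M_v^0$ is defined using $\mathfrak{sl}(d)^3/G$. Until the end of the proof of Proposition \ref{coprime}, $\fg$ denotes $\mathfrak{sl}(d)$ and we ignore shifts.

\subsection{Cuspidal objects}
Call $F\in\Ind\M_v^0$ \emph{cuspidal} if, for each $d=a+b$, the weight $a\mu+ab$ part of $F^\lambda$ vanishes. Exchanging the two blocks shows that the weight $a\mu-ab$ part then vanishes too. If $v$ is primitive, every object is cuspidal.

The fibers of $F$ at geometric points of $W^{-1}(0)$ are $\mathbb{Z}/2$-graded complexes, which vanish unless $x,y,z$ commute. Recall that a complex on an affine space has cohomology supported on any closed set outside of which its derived fibers vanish. For coherent $F$ and primitive $v$, part (a) below is the support lemma of \cite{PT2}.

\begin{lemma}\label{cusp}
Let $F\in\Ind\M^0_v$ be cuspidal.
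\begin{enumerate}
\item[(a)] The fiber of $F$ at $(x,y,z)$ vanishes unless $x,y,z$ are nilpotent.
\item[(b)] If the fiber at $(0,0,e)$ vanishes for a regular nilpotent $e$, then $F=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1.} Let $o\in\fl^3$, let $U^\pm\subset\fg^3$ be subspaces of weight $\pm1$, and put $U=o+U^++U^-$. Assume that $W|_U=0$, that $\dim U=2ab$, and that the fibers of $F$ vanish on $U\setminus\{o\}$. We claim that $F|_o=0$.

The complex $N=\Gamma(U,F|_U)$ is supported at $o$. Functions on $U^+$ have nonpositive weights, so by cuspidality the restriction $N_+$ of $N$ to $o+U^+$ has weights less than $a\mu+ab$. Let $\mathfrak m\subset\OO(U^-)$ be the ideal of the origin. Then
\[N=\operatorname*{colim}_j\RHom_{\OO(U^-)}(\OO(U^-)/\mathfrak m^j,N),\]
and the graded pieces are $N_+\otimes\det U^-\otimes\Sym^jU^-$. So the weights of $N$ are less than $a\mu+ab-\dim U^-$. Symmetrically, they are greater than $a\mu-ab+\dim U^+$. These two numbers are equal, so $N=0$.

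\emph{Step 2.} Let $o$ be a commuting triple in which, say, $x$ is not nilpotent. As $x$ is traceless, we may assume that $o\in\fl^3$ and that the two blocks of $x$ have disjoint spectra. Take $U^+=0\oplus\fu\oplus\fu$ and $U^-=0$. The only commuting triple in $U$ is $o$, so Step 1 proves (a).

\emph{Step 3.} Under the hypothesis of (b), we show that $F|_{(0,0,e)}=0$ for every nilpotent $e$, by descending induction on the dimension of its orbit. If $e$ is not regular, we may assume that it belongs to an $\mathfrak{sl}_2$-triple $(e,h,f)$ in some $\fl$. Let $\fg_f^\pm$ be the weight $\pm1$ parts of the centralizer $\fg_f$. They have the same dimension $r$, and $\dim[f,\fu]=ab-r$. Take
\[o=(0,0,e),\qquad U^+=[f,\fu]\oplus[f,\fu]\oplus\fg_f^+,\qquad U^-=0\oplus0\oplus\fg_f^-.\]
Then $\dim U=2ab$, and $W|_U=0$ because $\fu$ is abelian.

For $z$ in the Slodowy slice $e+\fg_f$ we have $[\fg,z]+\fg_f=\fg$, and so $\fg_z\cap[f,\fg]=0$. Hence commuting triples in $U$ have $x=y=0$. If moreover $z\neq e$, then $z$ is either not nilpotent or lies in a larger orbit. So Step 1 applies. In the end we obtain $F|_0=0$.

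\emph{Step 4.} The dual of a coherent factorization is represented by an equivariant coherent sheaf $N$ on $W^{-1}(0)$. It therefore suffices to show that $\langle N\rangle:=\Gamma(F\otimes N)^G$ is acyclic for all such $N$.

By (a), the invariants of positive degree act locally nilpotently on the cohomology of $\langle N\rangle$. Tensoring with the Koszul complex of a set of generating invariants, we may assume that $N$ is supported on the nullcone. Each irreducible representation then has finite multiplicity in $N$. Let $\mathfrak m$ be the ideal of $0$. We have $\bigcap_j\mathfrak m^jN=0$, because every orbit closure in the nullcone contains $0$. So for large $j$ the module $\mathfrak m^jN$ contains no dual of an admissible representation, and $\langle\mathfrak m^jN\rangle=0$. Finally, $\langle N/\mathfrak m^jN\rangle$ is acyclic because $F|_0=0$.
\end{proof}

\subsection{The Whittaker functor}
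Let $\fh=[\fn,\fn]^\perp$ be the space of matrices vanishing below the subdiagonal. The potential vanishes on $\cZ=(\fn\oplus\fn\oplus\fh)/B$, which is proper over $\fg^3/G$.

For $\bk\in\mathbb{Z}^{d-1}$, let $\chi_\bk$ be the character of $B$ of total weight $w$ whose first $a$ entries have sum $k_a+a(d-a)$. Let $\cG_\bk$ be the pushforward of $\chi_\bk\otimes\omega$, where $\omega$ is the relative dualizing sheaf. Then
\[\RHom(\cG_\bk,F)=R\Gamma(\cZ,F\otimes\chi_\bk^{-1}).\]
These are the Koszul duals of objects considered in \cite{GN}, \cite{PT1}. The entry $z_{a+1,a}$ is a function of $B$-weight $\alpha_a$. It defines a morphism $\phi_a\colon\cG_\bk\to\cG_{\bk-e_a}$, where $e_a$ is the $a$th basis vector. Put $\cG:=\cG_\bk$ for $k_a=\lfloor a\mu\rfloor$.

Let $f$ be the lower triangular Jordan block and $\Sigma\subset f+\operatorname{Lie}B$ the Kostant slice through $f$. Define
\[\Wh(F):=\Gamma(\fn\times\fn\times\Sigma,F).\]
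The involution $(x,y,z)\mapsto(z,-y,x)$ preserves $W$. Applying it gives $\cG'$ and $\Wh'$. These constructions are equivariant for scaling the three matrices separately, so they also make sense for our grading. The arguments apply to them verbatim.

\begin{lemma}\label{wh}
\begin{enumerate}
\item[(a)] If $a\mu-1\leq k_a\leq a\mu$ for all $a$, then $\cG_\bk\in\M^0_v$.
\item[(b)] Let $F\in\Ind\M^0_v$. Then $\RHom(\phi_a,F)$ is invertible if $k_a>a\mu$, or if $k_a=a\mu$ and $F$ is cuspidal. Moreover, $\RHom(\cG,F)=\Wh(F)$.
\item[(c)] The cohomology of $\Wh'(\cG_\bk)$ is one-dimensional, and $\Wh'(\phi_a)$ is zero on it.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We argue as in \cite{PT1}. We have $\chi_\bk\otimes\omega=\mu\mathbf 1-2\rho+\sum t_a\alpha_a$ with $t_a=k_a+1-a\mu\in[0,1]$. In the conormal bundle of $\fn^2\oplus\fh\subset\fg^3$, simple roots occur twice, the other positive roots three times, and negative roots not at all. So each character $\theta$ in the Koszul resolution satisfies
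\[\theta-\rho\in\mu\mathbf 1-3\rho+\sum_{\alpha>0}[0,3]\alpha.\]
This is the polytope in \eqref{window}, and the Borel--Weil--Bott theorem gives the claim.

(b) The cone of $\RHom(\phi_a,F)$ is the cohomology of $F\otimes\chi_\bk^{-1}$ on the divisor $z_{a+1,a}=0$. This divisor is a base change of $q$. So the cone depends only on the weight $k_a+ab$ part of $q_*p^*F$, which vanishes by Subsection \ref{top}.

Let all $k_a$ tend to infinity. We find that $\RHom(\cG,F)$ is the cohomology over the open set where all $z_{a+1,a}\neq0$. That open set is $\fn^2\times\Sigma\times B\C^*$.

(c) We use base change. In the variable $x$, the slice $\Sigma$ meets the Springer resolution transversally at one point, given by $f$ and the opposite Borel subgroup. It remains to restrict the Koszul factorization of $\fn^-\oplus\fh^-$, for the function $\Tr z[f,y]$, to $(y,z)\in\fn\oplus\fn$.

Let $\fg_1$ be the superdiagonal. The equations $y_\fn=0$ and $z_{[\fn,\fn]}=0$ form a regular sequence cutting out $0\oplus\fg_1$. The remaining equations are the diagonal entries of $y$, which vanish identically. Their partners in the factorization are the components of $[z,f]$, and these are linear coordinates on $\fg_1$. So we obtain the Koszul complex of $0\in\fg_1$. The map $\phi_a$ acts on it by a coordinate of $\fg_1$.
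\end{proof}

By Lemma \ref{cusp}(b), a cuspidal object killed by $\Wh$ or by $\Wh'$ is zero.

\subsection{Generators}

\begin{prop}\label{coprime}
If $v$ is primitive, then $\cG$ generates $\M^0_v$ and $\RHom(\cG,\cG)=\C$.
\end{prop}

\begin{proof}
All objects are cuspidal, so each of $\cG$ and $\cG'$ generates. By Lemma \ref{cusp}(a), the algebra $A=\RHom(\cG,\cG)=\Wh(\cG)$ has finite-dimensional cohomology.

We show that $A$ is concentrated in one degree for the grading in which $x,y,z$ have degrees $1,1,0$. Let $Y$ be the variety of pairs $(z,B')$, where $z\in\Sigma$ and $B'$ is a Borel subgroup with $z\in\fh'$. It is smooth of dimension $2(d-1)$. It is projective and flat over $\Sigma$, since the fibers are regular Hessenberg varieties of dimension $d-1$.

Over $Y$, the bundle $\fg^2$ carries the quadratic form $\Tr z[x,y]$. The factorization defined by the isotropic subbundle $\fn'\oplus\fn'$ is linear in $(x,y)$, and is given by a locally free Clifford module $C$. Its restriction to $J=\fn\oplus\fn$ is the complex $\Sym(J^*)\otimes C$, which computes $\Ext_{\bigwedge J}(\OO_Y,C)$.

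We have $\fn\cap\fg_z=0$, because $\fn$ kills a cyclic vector of $z$. So $J$ meets the radical of the form trivially, and $C$ is locally free over $\bigwedge J$. The complex is therefore a vector bundle $V$ on $Y$ placed in one degree, and $A=R\Gamma(Y,V)$. This is a perfect complex on $\Sigma\cong\A^{d-1}$, of amplitude $[0,d-1]$ and with cohomology of finite length. By the acyclicity lemma, it lies in one degree.

It follows that $A$ is formal. By Lemma \ref{wh}(c) and symmetry, $\cG'$ corresponds to a one-dimensional graded $A$-module. This module generates $\Perf A$, so $A$ is local. It is perfect, so its minimal free resolution is finite. The last differential of that resolution would be injective and would kill the socle. So there is no differential, and $A=\C$.
\end{proof}

We return to $\fg=\mathfrak{gl}(d)$. We replace $\cG_\bk$ by $\OO_{\A^3}\boxtimes\cG_\bk$, and define $\Wh$, $\Wh'$ and cuspidality by pushing forward along $\A^3$. For primitive $v$, write $\mathcal E_v:=\cG$. Then $\Wh\colon\M_v\to\Perf\C[x,y,z]$ is an equivalence sending $\mathcal E_v$ to the free module.

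\begin{prop}\label{gen}
Let $v=(d,w)$ be primitive, and let $A_n=\C[x,y,z]^{\otimes n}$. Then $\mathcal E_v^{\star n}$ generates $\M_{nv}$, and $\Ext^*(\mathcal E_v^{\star n},\mathcal E_v^{\star n})=A_n\rtimes\fS_n$.
\end{prop}

\begin{proof}
Write $\mathcal E=\mathcal E_v$. Since $a\mu\notin\mathbb{Z}$ for $0<a<d$, Lemma \ref{mackey} shows that $R_{v,(n-1)v}\mathcal E^{\star n}$ is an iterated extension of $n$ copies of $\mathcal E\boxtimes\mathcal E^{\star(n-1)}$. By induction, the Ext algebra is a free $A_n$-module on $n!$ generators of degree zero. Over the locus of distinct points in $(\A^2)^n$, it equals $A_n\rtimes\fS_n$ by factorization. The complement has codimension two, so the equality holds everywhere.

We prove generation by induction on $n$. Let $n\geq2$, and let $\mathbb E$ be the subcategory generated by $\mathcal E^{\star n}$. For $F\in\M_{nv}$, the module $\Ext^*(\mathcal E^{\star n},F)$ is finitely generated over $A_n$ by Subsection \ref{criterion}. As $A_n\rtimes\fS_n$ has finite global dimension, $\RHom(\mathcal E^{\star n},F)$ is a perfect module. Thus $\M_{nv}=\langle\mathbb E^\perp,\mathbb E\rangle$.

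By induction, $\mathbb E$ is generated by the products $\M_{iv}\star\M_{jv}$ with $i,j\geq1$. So $\mathbb E^\perp$ consists of the cuspidal objects. These are also left orthogonal to $\mathbb E$. Indeed, if $C$ is cuspidal, then $q_*p^*C^\vee$ has weights less than $ab-a\mu$, whereas $(A\boxtimes B)\otimes\det\fu^{-1}$ has weight $a\mu-ab$ for $A,B$ of slope $\mu$. Hence $\M_{nv}=\mathbb E\oplus\mathbb E^\perp$.

Let $C$ be the cuspidal summand of $\cG\in\M_{nv}$. Since $d\mu\in\mathbb{Z}$, Lemma \ref{wh}(a),(b) shows that the morphism $\phi_d$ with source $\cG$ lies in $\M_{nv}$ and is invertible on cuspidal summands. By Lemma \ref{wh}(c), $\Wh'(C)=0$, and so $C=0$. Every cuspidal $F$ now has $\Wh(F)=\RHom(C,F)=0$, so $F=0$.
\end{proof}

\subsection{Neighboring slopes}
Call $(u,v)$ a \emph{Farey pair} if $d_u,d_v\geq1$ and $d_vw_u-d_uw_v=1$. Then $\mu(u)>\mu(u+v)>\mu(v)$.

\begin{prop}\label{farey}
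Let $(u,v)$ be a Farey pair. For $A\in\M_v$ and $B\in\M_u$, there is a functorial exact triangle
\[B\star A\to A\star B\to\pr(A\star B).\]
The object $\pr(\mathcal E_v\star\mathcal E_u)$ is a shift of $\mathcal E_{u+v}$, and $\pr(-\star\mathcal E_u)\colon\M_v\to\M_{u+v}$ is an equivalence.
\end{prop}

\begin{proof}
Let $F$ be either product, and suppose that $R_{v_1,v_2}F\neq0$ with $\mu(v_1)>\mu(v_2)$. By Lemma \ref{mackey}, $v_1$ lies in the triangle with vertices $0,u,u+v$. This triangle has no other lattice points, so $v_1=u$. The lemma also gives $R_{u,v}F=B\boxtimes A$. The counit $B\star A\to A\star B$ becomes invertible after applying $R_{u,v}$, by the full faithfulness in Theorem \ref{P}. So its cone lies in $\M_{u+v}$, which gives the triangle.

The functor $\Wh$ takes sections over the scheme of tuples $(V,x,y,z,e)$, where $e$ is cyclic for $z$, and $x,y$ are scalar plus strictly triangular for the flag $V_i=\langle e,\dots,z^{i-1}e\rangle$. Let $V'\subset V$ be $z$-invariant of dimension $a$ and codimension $b$, and let $g$ be the characteristic polynomial of $z$ on $V/V'$. Then $V=V_b\oplus V'$. The induced flags on $V'$ and $V/V'$ are those of the cyclic vectors $g(z)e$ and $e$. The condition that $x,y$ preserve $V'$ is transverse, and says that they are block diagonal. By base change,
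\[\Wh(A\star B)\cong\Wh(A)\otimes_{\C[x,y]}\Wh(B)\]
up to a shift. As $g(z)e$ has degree $2b$, the shift is $\pm2b\cdot\operatorname{wt}(A)$, with a fixed sign, plus a term symmetric in $a$ and $b$ coming from $\det\fu^{-1}[ab]$.

So $\Wh(\mathcal E_u\star\mathcal E_v)\to\Wh(\mathcal E_v\star\mathcal E_u)$ is a map of free rank one modules over $\C[x,y,z_u,z_v]$, whose generators differ in degree by $\pm2$. Its cone is finitely generated over $\C[x,y,z]$, so the map is nonzero. It is thus multiplication by a form $\ell$ which is linear in $z_u,z_v$.

By Lemma \ref{cusp}(a), the invariant $\Tr z^2-(\Tr z)^2/d_{u+v}$ acts nilpotently on the cokernel. It acts as a nonzero multiple of $(z_u-z_v)^2$. Hence $\ell\in\C^*\cdot(z_u-z_v)$. The cokernel is therefore free of rank one over $\C[x,y,z]$, with $z_v$ acting as $z$. Both claims follow.
\end{proof}

\section{Hall algebras of surfaces}\label{surfaces}

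\subsection{Standard functors}
Let $v=(d,w)$ be primitive. A functor $E_v\colon D^b(S)\to\M_v$ is \emph{standard} if:
\begin{itemize}
\item its kernel is supported on the pairs $(x,F)$ where $F$ has cycle $d\cdot x$;
\item the object $E_v(\OO_S)$ is locally a shift of $\mathcal E_v$.
\end{itemize}
By the first condition, the action of $\OO_S$ on $E_v(\OO_S)$ is given by the identity of $\mathcal Ext^0(\mathcal E_v,\mathcal E_v)=\OO_S$. Let $\cH_n^v$ be the monad of the functor $E_v^{\star n}\colon D^b(S^n)\to\M_{nv}$ and its right adjoint.

\begin{prop}\label{monad}
Let $E_v$ be standard. Then $\M_{nv}\simeq\Perf\cH^v_n$. The cohomology sheaves of $\cH_n^v$ are locally free of finite rank over $S^n$ and vanish in negative degrees, and $H^0(\cH_n^v)=\OO_{S^n}\rtimes\fS_n$.
\end{prop}

\begin{proof}
The right adjoint of $E_v^{\star n}$ commutes with \'etale base change. By Proposition \ref{gen} it is conservative on $\Ind\M_{nv}$, so the Barr--Beck theorem gives the first claim.

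The kernel $\cH_n^v$ is supported on $S^n\times_{M_n}S^n$, which is finite over $S^n$. Its cohomology is computed locally by Proposition \ref{gen}. Factorization identifies $H^0$ with $\OO_{S^n}\rtimes\fS_n$ away from the diagonals, and this identification extends across codimension two.
\end{proof}

In particular, the kernel of $E_v^{\star n}$ has no negative self-extensions and is $\fS_n$-equivariant. So $E_v^{\star n}=\iota_n\circ\ind$ for a functor
\[\iota_n\colon D^b([S^n/\fS_n])\to\M_{nv},\]
where $\ind$ is induction from the trivial group. These equivariant structures are compatible with Hall products and factorization, because they are so away from the diagonals.

\subsection{A five-term relation}\label{fivesec}
Let $(u,v)$ be a Farey pair, and assume that standard functors $E_u$ and $E_v$ are given. Put $O=E_u(\OO_S)$ and define inductively
\[E_{v+(j+1)u}:=\pr(E_{v+ju}\star O).\]
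By Proposition \ref{farey}, these functors are standard, and locally there are exact triangles
\[O\star E_{v+ju}\to E_{v+ju}\star O\to E_{v+(j+1)u}.\]
So $E_v\star O^{\star n}$ is locally an iterated extension of the functors $O^{\star k}\star E_{v+(n-k)u}$ for $0\leq k\leq n$, without shifts. In particular, $\pr(E_v\star O^{\star j})=E_{v+ju}$.

The group $\fS_j$ acts on $O^{\star j}$, hence on $E_{v+ju}$. The automorphism group of a standard functor is $\Gamma(S,\OO_S)^*$, so all transpositions act by one sign $\sigma$. Looking at the transposition of the first two factors, we see that $\sigma$ does not depend on $j\geq2$. Let $O_n$ be the summand of $O^{\star n}$ on which transpositions act by $-\sigma$. Thus $O_1=O$, and $O_0$ is the unit.

\begin{prop}\label{five}
For $n\geq1$, there is an exact triangle of functors on $D^b(S)$:
\[O_n\star E_v\to E_v\star O_n\to O_{n-1}\star E_{u+v}.\]
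\end{prop}

\begin{proof}
Let $Y=E_v\star O^{\star n}$. Its only components in Theorem \ref{P} are functors
\[Y_k\colon D^b(S)\to\M_{ku}\otimes\M_{v+(n-k)u},\qquad 0\leq k\leq n,\]
and they carry $\fS_n$-actions. Locally, $Y_k$ is an iterated extension of copies of $X_k:=O^{\star k}\boxtimes E_{v+(n-k)u}$. These functors are supported over $M_k\times S$. Let $Z\subset M_k\times S$ be the locus where the last point belongs to the cycle. It is empty or of codimension two.

By Proposition \ref{monad}, the complex of sheaves $R\mathcal Hom(X_k,X_k)$ is built from pushforwards of vector bundles on $S^k\times S$ placed in nonnegative degrees. Its local cohomology along $Z$ thus lies in degrees at least $2$. This property is local, and is preserved by extensions and summands in either argument. Hence morphisms between summands of $Y_k$ and $X_k$ extend uniquely across $Z$. It therefore suffices to identify the isotypic part of $Y_k$ away from $Z$.

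Restrict $Y$ to the locus of pairs of sheaves with disjoint supports, take the component of class $(ku,\,v+(n-k)u)$, and apply $\mathrm{id}\otimes\pr$. We compute the result in two ways.

First apply this operation to the image of $\M_{k'u}\otimes\M_{v+(n-k')u}$. The second factor is supported at a single point. Since $u$ and $v$ are linearly independent, that point belongs to the second sheaf. So we get zero for $k'<k$. For $k'>k$, the second sheaf carries a product with first factor of class $(k'-k)u$, which $\pr$ kills. The result for $Y$ is therefore the restriction of $Y_k$ to the complement of $Z$.

On the other hand, by factorization and the same linear independence, the result is
\[\bigoplus_{|I|=k}O^{\star I}\boxtimes\pr(E_v\star O^{\star I^c})=\ind_{\fS_k\times\fS_{n-k}}^{\fS_n}X_k.\]
The transpositions of $\fS_{n-k}$ act on $X_k$ by $\sigma$. So the part on which all transpositions act by $-\sigma$ vanishes for $k\leq n-2$. It is $O_{n-1}\boxtimes E_{u+v}$ for $k=n-1$, and $O_n\boxtimes E_v$ for $k=n$. These two components form the stated triangle, since $R_{nu,v}$ kills $O_{n-1}\star E_{u+v}$ by Lemma \ref{mackey}.
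\end{proof}

\begin{thm}\label{shear}
The functor $\Phi=\pr(-\star O_n)\colon\M_{nv}\to\M_{n(u+v)}$ is an equivalence, and $\Phi\circ E_v^{\star n}\cong E_{u+v}^{\star n}$.
\end{thm}

\begin{proof}
Apply Proposition \ref{five} to move $O_n$ to the left past the $n$ factors. The functor $E_v^{\star n}\star O_n$ becomes an iterated extension of functors $O_k\star F_1\star\cdots\star F_n$, where $k$ of the $F_i$ are $E_v$ and the others are $E_{u+v}$. Since $\mu(u)>\mu(u+v)$, the terms with $k\geq1$ are killed by $\pr$. This proves the second claim, and gives a map of monads $\cH^v_n\to\cH_n^{u+v}$.

By Proposition \ref{monad}, it remains to show that this map is invertible. On cohomology it is a map of vector bundles on $S^n$, so we may remove the diagonals. There we test it on skyscraper sheaves.

Let $x_1,\dots,x_n$ be distinct points and $A_i=E_v(\OO_{x_i})$. By the second claim, $\Phi(A_1\star\cdots\star A_n)$ is supported over the cycle $d_{u+v}\sum x_i$. Near this cycle, factorization identifies $A_1\star\cdots\star A_n\star O_n$ with $\boxtimes_i(A_i\star O)$, functorially in the $A_i$, and identifies $\pr$ with $\pr^{\otimes n}$. So the map on Ext groups is the tensor product of $n$ maps from the case $n=1$. These are invertible by Proposition \ref{farey}.
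\end{proof}

\subsection{Proof of Theorem \ref{thmA}}
We show by induction on $d$ that each primitive $(d,w)$ admits a standard functor, and that $\M(nd)_{nw}\simeq\HH_n(S)$ for all $n$.

For $d=1$, pushforward along $S\times B\C^*\to\MM_1$ in weight $w$ is standard. Tensoring with the $w$th power of the determinant of the tautological bundle identifies $\M(n)_0$ with $\M(n)_{nw}$.

For $d\geq2$, write $(d,w)=u+v$ for a Farey pair $(u,v)$. Then apply Subsection \ref{fivesec} and Theorem \ref{shear}. The semi-orthogonal decomposition follows from Theorem \ref{P}. \qed

\section{The Hecke algebra of a surface}\label{heckesec}

From now on, $E$ is the pushforward along $S\times B\C^*\to\MM_1$ in weight zero, and $\cH_n:=\cH_n^{(1,0)}$.

\subsection{Hilbert schemes}

\subsubsection{}
Let $\cQ_m$ be the derived scheme of surjections $\OO_S\to F$ with $F$ of length $m$. The map $\pi\colon\cQ_m\to\MM_m$ is smooth, and the classical truncation of $\cQ_m$ is $\Hilb^m$.

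Suppose that $S$ is projective. The derived moduli space of rank one torsion-free sheaves with trivialized determinant and $c_2=m$ has tangent complex $\RHom(I,I)_0[1]$. This lies in degree zero, so the moduli space is $\Hilb^m$. Sending the kernel $I$ of $\OO_S\to F$ to $I\otimes\det(I)^{-1}$ thus defines a retraction $r\colon\cQ_m\to\Hilb^m$. For general $S$, we restrict $r$ from a compactification.

For $m=1$, the retraction identifies $\cQ_1$ with $\cS$. The triangle
\begin{equation}\label{dot}
\OO_\cS\to\OO_S\to\omega_S[2]
\end{equation}
defines a morphism $E\circ L\to E$, which is locally the generator $z$ of $\C[x,y,z]$. Applying it to the factors of $E^{\star n}$ gives pairwise commuting morphisms $\zeta_i\colon L_i\to\cH_n$.

\subsubsection{}
Let $X_m\subset\Hilb^m\times S^m$ be the isospectral Hilbert scheme. We use the following results.
\begin{itemize}
\item The scheme $X_m$ is flat over $\Hilb^m$. The structure sheaf of $X_m\times_{\Hilb^m}\Hilb^{m,m+1}$ has derived pushforward $\OO_{X_{m+1}}$, see \cite[Theorem 3.1 and its proof]{H}. These statements are \'etale local on $S$.
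\item The kernel $\OO_{X_m}$ defines an equivalence $\Psi\colon D^b([S^m/\fS_m])\to D^b(\Hilb^m)$, see \cite{BKR}, \cite{H}, and \cite{Kr} for this direction of the functor.
\end{itemize}
Define $\varepsilon:=\Psi^{-1}r_*\pi^*\colon\HH_m(S)\to D^b([S^m/\fS_m])$.

\begin{lemma}\label{aug}
There is an $\fS_m$-equivariant isomorphism $\varepsilon\circ E^{\star m}\cong\ind$. This holds with any retraction in place of $r$. For $r$ itself, the induced algebra map $\varepsilon\colon\cH_m\to\OO_{S^m}\rtimes\fS_m$ sends $\zeta_m$ to zero.
\end{lemma}

\begin{proof}
Let $\cF_m$ be the derived scheme of flags $I_m\subset\cdots\subset I_1\subset\OO_S$ whose successive quotients are line bundles on graphs of points of $S$. The kernel of $\pi^*E^{\star m}$ is the pushforward of $\OO_{\cF_m}$ to $\cQ_m\times S^m$. We claim that it is $\OO_{X_m}$.

Indeed, $\cF_{m+1}$ is the pullback to $\cF_m\times S$ of the derived projectivization of the universal ideal on $\cQ_m\times S$. Over $\Hilb^m\times S$, this projectivization is $\Hilb^{m,m+1}$, which has the expected dimension. The claim follows by induction, using base change and Haiman's results. Equivariance can be checked away from the diagonals.

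Let $\cF_m'$ be the flag scheme in which $\OO_S/I_1$ is an arbitrary point of $\cQ_1$. Tensoring a flag with $\det(I_1)^{-1}$ defines a retraction $\cF_m'\to\cF_m$ over $\Hilb^m\times S^m$. So the pushforward of $\OO_{\cF_m'}\to\OO_{\cF_m}$ has a section. By \eqref{dot}, the next map in the triangle is $\varepsilon(\zeta_m)$, which therefore vanishes.
\end{proof}

\begin{lemma}\label{nonzero}
For $S=\A^2$, we have $\zeta_1\neq s_1\zeta_2s_1$ in $\cH_2$.
\end{lemma}

\begin{proof}
Consider the Calogero--Moser family over the line with coordinate $t$:
\[\cY=\{(x,y,i,j,t)\mid[x,y]+ij=t,\ i\in\C^2\text{ is cyclic}\}/GL(2).\]
Its zero fiber is $\cY_0=\Hilb^2$. The scheme $\cQ_2$ is the derived zero locus of $j$ on $\cY_0$, which gives a retraction $\cQ_2\to\cY_0$. Define $\varepsilon$ using this retraction. It suffices to show that $\varepsilon(\zeta_2)=0$ and $\varepsilon(\zeta_1+\zeta_2)\neq0$.

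Take $x,y$ upper triangular and $j=(0,j_2)$. Impose the vanishing of the entries $(1,2)$ and $(2,2)$ of $[x,y]+ij$; the other two vanish identically. The $(2,2)$ entry is $i_2j_2$, and $i_2\neq0$. So the resulting scheme over $\cY_0\times S^2$ is $\cF_2$. The derived zero locus of $j_2$ on it is $\cF_2'$. This gives a retraction $\cF_2'\to\cF_2$, and $\varepsilon(\zeta_2)=0$ as in Lemma \ref{aug}.

The derived zero fiber of any stack over $\A^1$ carries an operator $\eta\colon\mathrm{id}\to[2]$, the obstruction to deforming an object to first order. It commutes with pullback and pushforward along maps defined over $\A^1$. Replacing $[x,y]=0$ by $[x,y]=t$ extends the Hall correspondence, $\pi$ and the retraction over $\A^1$. For $\MM_1$ the total space of this family is $\A^2\times B\C^*$, so $\eta$ acts on $E$ by $\pm\zeta$. Hence $\varepsilon(\zeta_1+\zeta_2)=\pm\eta$ on $\cY_0$.

The object $\Psi(\ind\OO_{(0,0)})$ is a sum of two shifted line bundles on the exceptional curve $C\cong\mathbb{P}^1$. If $\eta$ vanished on it, then $C$ would deform to first order in $t$, and $N_{C/\cY_0}$ would be a summand of $N_{C/\cY}$. But $\cY$ is the product of $\A^2$ and a small resolution of the threefold node. So these bundles are $\OO^2\oplus\OO(-2)$ and $\OO^2\oplus\OO(-1)^2$, a contradiction.
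\end{proof}

\subsection{Proof of Theorem \ref{thmB}}
The first claim is Proposition \ref{monad}. The map \eqref{pbw} formed with the $\zeta_i$ is invertible away from the diagonals by factorization. On cohomology it is a map of vector bundles on $S^n$, so it is invertible everywhere. For $n=2$, this gives
\[\Hom(L_1,\cH_2)=\Hom(L_1,L_1\oplus L_2)\oplus\bigoplus_{p+q=2}H^q\big(S^2,\textstyle\bigwedge^pT\otimes\omega_1\big)\oplus\Gamma(S,\OO)\tau_{12},\]
where $\omega_1$ is the pullback of $\omega_S$ from the first factor.

The element $\zeta_1-s_1\zeta_2s_1$ vanishes away from the diagonal. Removing a subset of codimension two is injective on $H^0$ and $H^1$ of vector bundles. Therefore
\[\zeta_1-s_1\zeta_2s_1=c\,\tau_{12}+\delta,\qquad c\in\Gamma(S,\OO),\quad\delta\in H^2(S^2,\omega_1).\]
The function $c$ can be computed locally, since all retractions of $\cS$ are isomorphic when $S$ is affine. On $\A^2$ it is translation invariant, and $\delta=0$. So $c$ is a nonzero constant by Lemma \ref{nonzero}.

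Let $\delta_{ij}$ be the pullback of $\delta$ from the factors $i$ and $j$. It comes from a class on $S^n$, so it commutes with all $\zeta_k$ and $\delta_{kl}$. Put
\begin{equation}\label{normalize}
z_i:=c^{-1}\Big(\zeta_i-\sum_{j>i}\delta_{ij}\Big).
\end{equation}
These elements commute and still satisfy \eqref{pbw}. The relations \eqref{hecke} follow from the case $n=2$ by substitution. \qed

\medskip
By Lemma \ref{aug}, $\varepsilon(z_m)=0$ in $\cH_m$. The relations \eqref{hecke} then show that the $z_i$ map to Jucys--Murphy elements:
\begin{equation}\label{jm}
\varepsilon(z_i)=\sum_{j>i}\tau_{ij}.
\end{equation}

\section{Derived invariance}\label{invariance}

In this section, $S$ is projective.

\subsection{The centralizer construction}
Let $\mathcal C_m=\QCoh([S^m/\fS_m])$. Fix $n$ and consider
\[P_N\colon\QCoh(S^n)\to\operatorname{Fun}(\mathcal C_N,\mathcal C_{n+N}),\qquad a\mapsto\ind_{\fS_N}^{\fS_{n+N}}(a\boxtimes-).\]
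Let $\cB_N$ be the monad of $P_N$. Let $\Lambda_N$ be the algebra of Hochschild cochains of $\mathcal C_N$, that is, of endomorphisms of its identity functor. Precomposition gives an algebra map $1\otimes\Lambda_N\to\cB_N$.

By Lemma \ref{aug}, $P_N$ is the composite of $E^{\star n}$ with the functor
\[A\mapsto\varepsilon(A\star\iota_N(-)).\]
The action of $\Lambda_N$ by precomposition is natural in all functors. So we obtain a map of algebras under $1\otimes\Lambda_N$:
\[\gamma_N\colon\cH_n\otimes\Lambda_N\to\cB_N.\]

\begin{prop}\label{stable}
The map $\gamma_N$ is invertible on cohomology sheaves in degrees at most $N$. Moreover, $H^{<0}(\Lambda_N)=0$ and $H^0(\Lambda_N)=\C$.
\end{prop}

\begin{proof}
Call the indices $n+1,\dots,n+N$ \emph{passive}. By adjunction,
\[\cB_N=\Big(\bigoplus_{g\in\fS_{n+N}}\cB_g\Big)^{\fS_N}.\]
Here $\cB_g$ is obtained from the kernel $g$ by $!$-restriction to the diagonal in each passive coordinate, followed by pushforward along these coordinates.

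Suppose that $g$ moves a passive index $j$. Then the restriction in the $j$th coordinate is transverse. It deletes $j$ from its cycle and contributes a factor $L$. Therefore
\[\cB_g=\bar g\,L_1^{\alpha_1}\cdots L_n^{\alpha_n}\otimes\bigotimes_\kappa HH^*(S,L^{|\kappa|-1}).\]
Here $\bar g\in\fS_n$ is obtained by deleting all passive indices, $\alpha_i$ is the number of passive indices immediately following $i$ in its cycle, and $\kappa$ runs over the cycles with only passive indices. For $g=(ij)$ with $i\leq n<j$, the isomorphism $L_i\to\cB_g$ is $\tau_{ij}$. By successive deletion, a product of such $\tau_{ij}$ with distinct $j$ gives an isomorphism $L^\alpha\to\cB_g$, where $g$ is the product of the transpositions.

Since $S$ is projective, $HH^0(S)=\C$. Define the \emph{support} of a homogeneous pure tensor in $H^*(\cB_g)$ as the set of passive indices which are moved by $g$ or carry a class in $HH^{>0}(S)$. A product of classes is supported in the union of their supports. So the size of the support defines an algebra filtration. In the associated graded algebra, only products of classes with disjoint supports survive.

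Let $\Lambda^{(k)}$ be the space of $\fS_k$-invariant classes of full support for $n=0$ and $N=k$. A passive cycle of length $l\geq2$ has degree at least $2l-2\geq l$. So $\Lambda^{(k)}$ lies in degrees at least $k$. Taking $\fS_N$-invariants gives
\[\operatorname{gr}H^*(\Lambda_N)=\bigoplus_{k\leq N}\Lambda^{(k)},\qquad
\operatorname{gr}H^*(\cB_N)=\bigoplus_{\bar g\in\fS_n}\ \bigoplus_{|\alpha|+k\leq N}\bar gL^\alpha\otimes\Lambda^{(k)}.\]
This proves the claim about $\Lambda_N$.

By \eqref{normalize} and \eqref{jm},
\[\gamma_N(z_i)=\sum_{j>i}\tau_{ij}+c^{-1}\sum_{j>n}\delta_{ij}.\]
On cohomology sheaves, the terms $\tau_{ij}$ with $j\leq n$ vanish for degree reasons, and the second sum takes values in $\OO_{S^n}\otimes H^2(\Lambda_N)$. After a triangular change of variables, we may thus replace $\gamma_N(z_i)$ by $J_i=\sum_{j>n}\tau_{ij}$.

Let $|\alpha|+k\leq N$. By the description of products above, the leading terms of $\bar gJ^\alpha\Lambda^{(k)}$ map isomorphically to the summand $\bar gL^\alpha\otimes\Lambda^{(k)}$. All other summands of the source lie in degrees at least $2|\alpha|+k>N$.
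\end{proof}

\subsection{Proof of Theorem \ref{thmC}}
By Theorems \ref{thmA} and \ref{thmB}, it suffices to compare $\cH_n$ with the algebra $\cH_n'$ of $S'$.

We pass to the limit in $N$ by an ultraproduct. Fix a nonprincipal ultrafilter $\mathcal U$ on $\mathbb{N}$. For a sequence of kernels or of complexes $K_N$, put
\[\ul(K_N)=\operatorname*{colim}_{U\in\mathcal U}\prod_{N\in U}K_N.\]
This functor is exact, left t-exact and lax monoidal. Let $K=\ul(\C)$, which is an algebraically closed field. Then $\Lambda=\ul(\Lambda_N)$ and $\cB=\ul(\cB_N)$ are $K$-algebras.

For a perfect kernel $F$, we have $F\otimes\Lambda\cong\ul(F\otimes\Lambda_N)$. This can be tested against perfect complexes, where it holds because the total Ext groups are finite-dimensional. By \eqref{pbw}, $\cH_n$ is the sum of a perfect kernel and a kernel in arbitrarily high degrees. So the same isomorphism holds for $F=\cH_n$. Proposition \ref{stable} now gives an isomorphism $\cH_n\otimes\Lambda\cong\cB$ of $K$-algebras under $1\otimes\Lambda$.

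By Orlov's theorem, the equivalence $D^b(S)\simeq D^b(S')$ is given by a kernel. Its exterior tensor powers give equivalences $\mathcal C_m\simeq\mathcal C'_m$ commuting with induction. They also identify the monoidal categories of kernels on $S^n$ and on $S'^n$. Under these identifications, the maps $1\otimes\Lambda_N\to\cB_N$ for $S$ and for $S'$ correspond. We obtain an isomorphism of $K$-algebras under $1\otimes\Lambda$:
\[\theta\colon\cH_n\otimes\Lambda\xrightarrow{\sim}\cH_n'\otimes\Lambda.\]

The algebra $\Lambda$ has an augmentation $\Lambda\to K$. Indeed, in a strictly unital minimal $A_\infty$-model, the part of degree zero is $K$ and the part of positive degree is an ideal. Consider the algebra map
\[\cH_n\otimes K\to\cH_n\otimes\Lambda\xrightarrow{\ \theta\ }\cH'_n\otimes\Lambda\to\cH'_n\otimes K.\]
As a map of kernels it is $\theta\otimes_\Lambda K$, so it is invertible.

Finally, $S$, $S'$ and the kernel of the equivalence are defined over a countable field $k\subset\C$. So are $\cH_n$ and $\cH_n'$, whose formation commutes with extension of scalars. The fields $K$ and $\C$ are algebraically closed and have the cardinality of the continuum, so they are isomorphic over $k$. Such an isomorphism gives $\cH_n\cong\cH_n'$, and hence $\HH_n(S)\simeq\HH_n(S')$. \qed

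\subsection{Comparison with symmetric products}

\begin{prop}\label{notsym}
For $n\geq3$, there is no equivalence $\HH_n(S)\simeq D^b([\cS^n/\fS_n])$ compatible with the natural functors from $D^b(S^n)$.
\end{prop}

\begin{proof}
Such an equivalence would identify $\cH_n$ with $\Sym(\bigoplus L_i)\rtimes\fS_n$. On $H^0$ it could only rescale $\fS_n$ by a character. So there would be commuting morphisms $z_i'\colon L_i\to\cH_n$ which satisfy \eqref{pbw} and are permuted by $\fS_n$.

Evaluate on $\OO_p^{\boxtimes n}$ for a point $p\in S$, and choose a basis $\xi,\eta$ of $T_p$. We obtain an algebra with underlying space $\bigwedge(T_p^{\oplus n})\otimes\C[z_1,\dots,z_n]\otimes\C\fS_n$. In it $\tau_{ij}=t_{ij}\cdot(ij)$, where $t_{ij}=\pm(\xi_i-\xi_j)(\eta_i-\eta_j)$ is the Casimir element of Serre duality. The $z_i$ and $\tau_{ij}$ are natural transformations, so they commute with the exterior algebra. Put
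\[T_i=\sum_{j\neq i}\tau_{ij},\qquad T=\sum_{i<j}\tau_{ij},\qquad\tilde z_i=z_i-\sum_{j>i}\tau_{ij}+\tfrac12T_i.\]
By \eqref{hecke}, the $\tilde z_i$ are permuted by $\fS_n$, and $\sum z_j$ is central. Equivariance then forces
\[z_i'=a\tilde z_i+a'\textstyle\sum_jz_j+bT_i+b'T+\beta_i,\]
with scalars $a\neq0,a',b,b'$ and with $\beta_i\in\bigwedge^2(T_p^{\oplus n})$.

Consider the part of $[z_1',z_2']=0$ which is linear in the $z_j$. Its coefficient of $(13)$ is $ab'(z_1-z_3)t_{13}$, so $b'=0$. Its coefficient of $(12)$ is then $2ab(z_1-z_2)t_{12}$, so $b=0$. Hence $[\tilde z_1,\tilde z_2]=0$.

By \eqref{jm}, $\varepsilon(\tilde z_i)=T_i/2$, so $[T_1,T_2]=0$. But the coefficient of $(123)$ in $[T_1,T_2]$ is a sum of three terms $\pm t_{12}t_{23}$, which is nonzero.
\end{proof}

\end{document}
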